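# Puig's finiteness conjecture for dihedral and generalised quaternion defect groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all blocks of finite groups with dihedral defect groups up to splendid Morita equivalence. We also show that every block with generalised quaternion defect groups is Morita equivalent to a principal block, through a bimodule with endotrivial source. Puig's finiteness conjecture follows for both families. One ingredient, valid for all primes, is that the Bonnafé–Rouquier bimodules have endopermutation sources of order at most two.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $2$, and let $B_0(H)$ denote the principal block of $kH$. "Dihedral" and "quaternion" refer to dihedral and generalised quaternion groups of order $2^n\ge 8$.

A Morita equivalence of blocks is *splendid* if it is induced by a trivial source bimodule. Such an equivalence exists exactly when the blocks have isomorphic source algebras. Puig's conjecture asserts that the blocks with a given defect group form finitely many splendid Morita equivalence classes.

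### Previous results

Erdmann [Er2] described the basic algebras of blocks with dihedral defect groups, up to a scalar $c\in\{0,1\}$ when there are two simple modules. Bleher [Bl] proved that $c=0$ if the block is dominated by a quaternion block of a double cover. Eisele [Ei] removed this hypothesis, and Macgregor [Mac] completed the classification up to Morita equivalence.

Source algebras were classified in the following cases:

- Klein four defect groups, by Craven, Eaton, Kessar and Linckelmann [CEKL];
- principal dihedral and quaternion blocks, by Koshitani and Lassueur [KL1, KL2];
- dihedral blocks whose defect groups are Sylow subgroups, by Koshitani, Lassueur, Tuvay and Yılmaz [KLTY].

Eaton, Eisele, Kessar, Linckelmann and Schaeffer Fry [EEKLS] gave a possibly redundant list of the Morita classes of quaternion blocks. They leave open whether every class contains a principal block. They also name the unknown sources of the Bonnafé–Dat–Rouquier bimodules as the main obstacle to Puig's conjecture in this case. The announced proof of Donovan's conjecture [OA] is a finiteness statement for Morita classes, not for source algebras.

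### New results

**Theorem A.** *Let $B$ be a block of any finite group, with dihedral defect groups of order $2^n$. Then $B$ is splendidly Morita equivalent to the principal block of exactly one of the following groups, where $q$ is any fixed prime power satisfying the stated condition:*

1. $D_{2^n}$;
2. $\mathrm{PGL}_2(q)$ *with* $(q-1)_2=2^{n-1}$;
3. $\mathrm{PGL}_2(q)$ *with* $(q+1)_2=2^{n-1}$;
4. $\mathrm{PSL}_2(q)$ *with* $(q-1)_2=2^{n}$;
5. $\mathrm{PSL}_2(q)$ *with* $(q+1)_2=2^{n}$;
6. $A_7$, *if* $n=3$.

**Theorem B.** *Let $B$ be a block of a finite group $G$ with quaternion defect group $D$ of order $2^n$. Then a bimodule with endotrivial source induces a Morita equivalence between $B$ and the principal block of exactly one of:*

- $Q_{2^n}$;
- $\mathrm{SL}_2(q)$ *with* $(q\pm1)_2=2^{n-1}$ *(two classes);*
- *the double cover* $2.\mathrm{PGL}_2(q)\le \mathrm{SL}_2(q^2)$ *with* $(q\pm1)_2=2^{n-2}$, *if* $n\ge4$ *(two classes);*
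- $2.A_7$, *if* $n=4$.

*Each Morita class contains at most eight splendid classes. If $Z(D)\le Z(G)$, the equivalence can be chosen splendid.*

Thus **Puig's conjecture holds for all dihedral and quaternion groups**. Morita equivalences with endopermutation source lift to complete discrete valuation rings with residue field $k$ [KeL]. Hence Theorem B also answers the question of [EEKLS] over such rings.

**Theorem C.** *In every non-defining characteristic, the indecomposable summands of the Bonnafé–Rouquier bimodules have endopermutation sources of order at most $2$ in the Dade group.*

Theorem 3.2 is a precise, equivariant form of Theorem C. Theorems A and B use the classification of finite simple groups. Semidihedral defect groups are not treated.

The proof of Theorem A attaches two integers to a dihedral block, whose vanishing gives the conclusion. We reduce to groups $N$ or $N.2$ with $N$ quasisimple, and then to quasi-isolated blocks by Theorem C. In the remaining cases a self-duality forces both integers to vanish. The use of self-duality comes from [CEKL], and the strategy of gluing local equivalences comes from [Li2, KL1].

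## 2. Quoted results

We write $l(B)$ for the number of simple $B$-modules.

**2.1. Endopermutation sources** (Puig; see [Li1, §§9.7, 9.11]). Suppose a Morita equivalence between $B$ and $B'$ has endopermutation source $W$. Then the blocks have isomorphic defect groups and fusion systems, and the source algebra of $B$ is determined by $W$ and the source algebra of $B'$.

We call this a *torsion equivalence* if $W$ has finite order in the Dade group. Torsion equivalences are closed under inversion and, by the Mackey formula, under composition. A block is **good** if it is torsion equivalent to a principal block.

We use three facts from [CT].

- The Dade group of a dihedral group or four-group is torsion-free. For these defect groups, torsion equivalences are therefore splendid.
- For $D$ quaternion, the torsion subgroup of the Dade group is the group of endotrivial modules. It has order $8$ and is the kernel of deflation to $D/Z(D)$.
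- An endotrivial module for a dihedral group is stably trivial if its restrictions to all four-subgroups are.

**2.2. Tame blocks** [Bra, Ol, Er2]. If the defect group $D$ is a four-group, dihedral or quaternion, then $l(B)\le3$, and $l(B)=1$ exactly when $B$ is nilpotent.

A dihedral $D$ has two classes of four-subgroups, represented by $V_1,V_2$. They are not conjugate in the fusion system. Exactly $l(B)-1$ of them have automiser $S_3$, and these automisers determine the fusion system. All character heights are at most $1$.

If $D$ is quaternion of order $2^n$, all heights are at most $n-2$. When $l(B)=3$, all elements of order $4$ are fused. When $l(B)=2$, the height zero degrees have the form $x$ and $x+y$. The other degrees are then $y$ and $2x+y$, and these two have different heights.

**2.3. Nilpotent blocks** ([KP]; [Li1, §§8.11, 8.12]). A nilpotent block with defect group $D$ has source algebra $\mathrm{End}_k(W)\otimes kD$. Here $W$ is a source of its simple module, and $W$ is endopermutation.

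Suppose $B$ has defect group $D$ and covers a $G$-stable nilpotent block $c$ of $N\trianglelefteq G$. Then $B$ is Morita equivalent to a block of an odd central extension of a group $L$, where $L$ is an extension of $D\cap N$ by $G/N$. The source of this equivalence is a source of the simple module of the nilpotent block $kNDc$.

**2.4. Four-groups** [CEKL]. A block with defect group a four-group $V$ is splendidly Morita equivalent to $kV$, $kA_4$ or $B_0(A_5)$.

**2.5. Permutation modules** (Broué; see [BP, §5]). Let $X$ be a $2$-permutation $k\Gamma$-module. Its indecomposable summands with vertex $R$ correspond to the indecomposable projective summands of the Brauer quotient $X(R)$ over $N_\Gamma(R)/R$.

For a Brauer pair $\pi=(R,e)$ put $X(\pi)=eX(R)$. If $X$ is indecomposable, the pairs with $X(\pi)\neq0$ are the conjugates of the subpairs of one *maximal pair* $\pi_0=(R_0,e_0)$. Moreover, $X$ is determined by the indecomposable projective $k[N_\Gamma(\pi_0)/R_0]$-module $X(\pi_0)$.

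**2.6. Stable equivalences.** Suppose two blocks have the same defect group $D$ and the same fusion system. Let $i,j$ be source idempotents, with associated Brauer pairs $(Q,e_Q)$ and $(Q,f_Q)$. A summand $M$ of $kGi\otimes_{kD}jkH$ induces a stable equivalence of Morita type if and only if $e_QM(\Delta Q)f_Q$ induces a Morita equivalence for all $1\ne Q\le D$ [Li2, Theorem 3.1]. Such *splendid* stable equivalences preserve trivial source modules and the isomorphism types of vertices.

A stable equivalence of Morita type between non-simple blocks that sends simple modules to simple modules is induced by a Morita equivalence. That equivalence is given by the non-projective summand of the bimodule [Li3].

## 3. Sources of the Bonnafé–Rouquier bimodules

In this section $k$ has arbitrary characteristic $\ell>0$. The following lemma is due to Bouc [Bou]; see also [Mi].

**Lemma 3.1.** *Let $C$ be a bounded complex of permutation modules for an $\ell$-group $S$. If $C(R)$ has cohomology only in degree $0$ for every $R\le S$, then $H^0(C)$ is a permutation module.*

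*Proof.* Consider a map of permutation modules that is surjective on all Brauer quotients. By induction on $|R|$ it is surjective on $R$-fixed points for every $R$, so it splits. Hence, if the last nonzero term of $C$ has positive degree, we can remove it by splitting off a contractible summand. Dually, we can remove the terms of negative degree. ∎

Let $\mathbf G$ be a connected reductive group over $\overline{\mathbb F}_p$, where $p\ne\ell$, with Steinberg endomorphism $F$. Let $\mathbf P=\mathbf L\mathbf U$ be a parabolic subgroup with $F$-stable Levi complement $\mathbf L$. Let $s\in\mathbf L^{*F}$ be a semisimple $\ell'$-element with $C^\circ_{\mathbf G^*}(s)\le\mathbf L^*$. Write $e_s^{\mathbf L}$ and $e_s^{\mathbf G}$ for the idempotents of the corresponding $\ell$-series.

Let $\rho$ be an automorphism of the algebraic group $\mathbf G$, possibly trivial, of $\ell$-power order. Assume that it commutes with $F$ and stabilises $\mathbf L$, $\mathbf P$ and $e_s^{\mathbf L}$. Put
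$$\hat G=\mathbf G^F\rtimes\langle\rho\rangle,\qquad \hat L=\mathbf L^F\rtimes\langle\rho\rangle,\qquad \Gamma=(\mathbf G^F\times\mathbf L^F)\,\Delta\hat L .$$
The group $\Gamma$ acts on the Deligne–Lusztig variety
$$\mathbf Y=\{g\mathbf U\in\mathbf G/\mathbf U: g^{-1}F(g)\in\mathbf U\,F(\mathbf U)\}.$$
Set $M=H_c^{\dim\mathbf Y}(\mathbf Y,k)e_s^{\mathbf L}$.

**Theorem 3.2.** *Both $M\otimes_kM^*$ and $M\otimes_kM$ are $\ell$-permutation $k\Gamma$-modules. Hence every indecomposable summand of $M$ has an endopermutation source of order at most $2$.*

*Proof.* Rickard [Ri] constructs a bounded complex $G\Gamma_c(\mathbf Y,k)$ of $\ell$-permutation $k\Gamma$-modules whose Brauer quotient at any $\ell$-subgroup $R$ computes $H^*_c(\mathbf Y^R,k)$. Put $C=G\Gamma_c(\mathbf Y,k)e_s^{\mathbf L}$.

Let $Q$ be the projection of $R$ to $\hat L$. We apply the following results to the possibly disconnected group $\mathbf G\rtimes\langle\rho\rangle$.

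- If $\mathbf Y^R\neq\emptyset$, then $R$ is $(\mathbf G^F\times1)$-conjugate to $\Delta Q$. The variety $\mathbf Y^{\Delta Q}$ is the Deligne–Lusztig variety of $C_{\mathbf G}(Q)$ attached to $C_{\mathbf U}(Q)$ [BDR, §3].
- The idempotent $\mathrm{Br}_Q(e_s^{\mathbf L})$ is a sum of idempotents of $(C^\circ_{\mathbf G}(Q),C^\circ_{\mathbf L}(Q))$-regular series [BDR, §4]. Here regular means that the analogue of $C^\circ_{\mathbf G^*}(s)\le\mathbf L^*$ holds.
- The cohomology of a Deligne–Lusztig variety in a regular series is concentrated in the degree equal to its dimension [BR, Théorème 11.7].

Consider the $\overline{\mathbb F}_p\hat L$-module $E=\mathrm{Lie}(\mathbf U)/\mathrm{Lie}(\mathbf U\cap F\mathbf U)$, inflated to $\Gamma$. Since $p\nmid|Q|$,
$$\dim\mathbf Y^{\Delta Q}=\dim C_{\mathbf U}(Q)-\dim C_{\mathbf U\cap F\mathbf U}(Q)=\dim E^R .$$
Thus, for every $\ell$-subgroup $R\le\Gamma$, the complex $C(R)$ has no cohomology outside degree $\dim E^R$. For $R=1$ its cohomology is $M$.

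Restrict to a Sylow $\ell$-subgroup $S$ of $\Gamma$. Brauer quotients commute with duals and tensor products of permutation modules. Lemma 3.1 therefore applies to $C\otimes_k C^*$, and shows that $M\otimes M^*$ is a permutation $kS$-module.

For $M\otimes M$ we use a representation sphere, as in [BY]. Lift $E|_S$ to a complex representation $\tilde E$ with the same Brauer character. Let $\Sigma$ be the reduced chain complex of an equivariant triangulation of its one-point compactification. Then $\Sigma(R)$ has cohomology $k$, in cohomological degree $-2\dim E^R$. Lemma 3.1 applies to $C\otimes C\otimes\Sigma$, whose cohomology is $M\otimes M$.

If $W$ is a source of a summand of $M$, it follows that $W\otimes W^*$ and $W\otimes W$ are permutation modules. ∎

The bimodules of [BDR] extend $M$ across an index prime to $\ell$, so the same conclusion holds for them.

**Corollary 3.3.** *Assume also that $C_{\mathbf G^*}(s)^F\le\mathbf L^*$, and let $K\trianglelefteq\hat G$ centralise $\mathbf G$. Then $K\le\hat L$, and every block of $\hat G/K$ in the image of $k\hat Ge_s^{\mathbf G}$ is torsion equivalent to a block of $\hat L/K$.*

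*Proof.* The group $K$ normalises $\mathbf L$ and $\mathbf P$, so $K\le\hat L$. It is central-by-cyclic, hence abelian. The normal subgroup $\Delta K$ of $\Gamma$ acts trivially on $\mathbf Y$.

By [BR] and [CE, Theorem 10.1], $M$ induces a Morita equivalence between $k\mathbf G^Fe_s^{\mathbf G}$ and $k\mathbf L^Fe_s^{\mathbf L}$. By [Mar], $\hat M=\mathrm{Ind}_\Gamma^{\hat G\times\hat L}M$ does so between $k\hat Ge_s^{\mathbf G}$ and $k\hat Le_s^{\mathbf L}$. If $I$ is the augmentation ideal of $kK$, then $I\hat M=\hat MI$. Hence $\hat M/I\hat M$ induces a Morita equivalence between the quotient algebras.

Let $(R,W)$ be a vertex and source of a summand of $M$. Then $R\ge\Delta K_\ell$. Also $R\cap(\hat G\times1)=1$, because $M$ is projective over $\mathbf G^F$ and $W$ is endopermutation with vertex $R$. So $R\cap(K\times K)=\Delta K_\ell$, which acts trivially on $W$. Every indecomposable summand of $\hat M/I\hat M$ is therefore a summand of a module induced from such a $k[R/\Delta K_\ell]$-module $W$. Its source is consequently torsion. ∎

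## 4. A criterion for dihedral blocks

From now on $k$ has characteristic $2$. In this section $B$ is a block of $kG$ with dihedral defect group $D$. **We assume that all blocks with smaller dihedral defect groups are good.** Fix a maximal Brauer pair $(D,e_D)$, with subpairs $(Q,e_Q)$, fusion system $\mathcal F$ and source idempotent $i$.

### Gluing

**Lemma 4.1.** *Let $1\neq Q\le D$ be fully normalised, and put $P=N_D(Q)$ and $G_Q=N_G(Q,e_Q)$. If $\mathrm{Aut}_{\mathcal F}(Q)$ is a $2$-group, the source algebra of $kG_Qe_Q$ is $kP$. Otherwise it is $kS_4$. As an interior $P$-algebra it depends only on $\mathcal F$ and $Q$.*

*Proof.* The block has defect group $P$, which is dihedral or a four-group.

In the first case $G_Q$ centralises an involution $u\in Q$. So the fusion system of the block is trivial, and the block is nilpotent. Its simple module is inflated from a nilpotent block with defect group $P/\langle u\rangle$. That group has order $2$, is a four-group, or is dihedral and smaller than $D$. The simple module thus has trivial source, and 2.3 applies.

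In the second case $Q$ is a four-group, $P\cong D_8$ and $G_Q/C_G(Q)\cong S_3$. Apply 2.3 to $C_G(Q)\trianglelefteq G_Q$. The source is an indecomposable module for $P/Q\cong C_2$ with full vertex, so it is trivial. The group $L$ is $S_4$, and $H^2(S_4,k^\times)=0$. Finally, the embedding $P\to S_4$ must send $Q$ to $O_2(S_4)$, and all such embeddings are conjugate. ∎

Let $H$ be any finite group with Sylow $2$-subgroup $D$ and fusion system $\mathcal F$. Let $j$ be a source idempotent of $B_0(H)$, and let $f_Q$ be the principal block of $C_H(Q)$. Put $\pi_Q=(\Delta Q,e_Q\otimes f_Q)$.

**Proposition 4.2.** *There is a unique indecomposable $2$-permutation $k[G\times H]$-module $M$ with maximal pair $\pi_D$. It is a summand of $kGi\otimes_{kD}jkH$, and it induces a stable equivalence of Morita type between $B$ and $B_0(H)$.*

*Proof.* Let $Q\le D$ be fully normalised. Put $P=N_D(Q)$ and $I=N_{G\times H}(\pi_Q)$. The block $e_P\otimes f_P$ has central defect group, so it has one simple module. The automorphisms of $P$ that stabilise $Q$ form a $2$-group. Hence $kN_I(\pi_P)(e_P\otimes f_P)$ also has one simple module. By 2.5 we obtain:

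> (U) There is at most one indecomposable $2$-permutation $kI$-module with maximal pair $\pi_P$.

For $Q=1$ this is the uniqueness of $M$. For existence, note that $kGi\otimes_{kD}jkH$ is relatively $\Delta D$-projective and has nonzero Brauer quotient at $\pi_D$.

By 2.6 it remains to show that $M(\pi_Q)$ is a Morita bimodule for all $Q\ne1$. We use downward induction on $|Q|$, and may assume that $Q$ is fully normalised. Put $Y=M(\pi_Q)$, a $kI$-module.

*Step 1: every pair $\pi\ge\pi_Q$ of $I$ with $Y(\pi)\ne0$ is $I$-conjugate to some $\pi_R$ with $Q\le R\le P$.* We have $Y(\pi)=M(\pi)$. So there are $Q_1\trianglelefteq T\le D$ and $\gamma\in G\times H$ with $\pi={}^\gamma\pi_T$ and $\pi_Q={}^\gamma\pi_{Q_1}$. As $Q$ is fully normalised, some morphism $\psi:N_D(Q_1)\to P$ in $\mathcal F$ sends $Q_1$ to $Q$. Realise $\psi$ in both factors by an element $\gamma'\in G\times H$. Then $\gamma'\gamma^{-1}$ lies in $I$ and sends $\pi$ to $\pi_{\psi(T)}$.

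*Step 2: $Y$ is indecomposable, with maximal pair $\pi_P$.* For $Q=D$ this is 2.5. Otherwise write $Y=Y_1\oplus Y_2$, with $Y_1$ indecomposable and $Y_1(\pi_P)\ne0$.

For $Q<R\le P$, the module $Y(\pi_R)=M(\pi_R)$ is indecomposable by induction, and $Y_1(\pi_R)\neq0$. Hence $Y_2(\pi_R)=0$. By Step 1, $Y_2$ is projective over $I/\Delta Q$. Its induction to $N_{G\times H}(\Delta Q)/\Delta Q$ is a projective summand of $M(\Delta Q)$. Since $\Delta Q$ is not a vertex of $M$, we get $Y_2=0$.

*Step 3.* By Lemma 4.1, $kG_Qe_Q$ and $B_0(N_H(Q))$ have isomorphic source algebras as interior $P$-algebras. Let $L$ be the resulting splendid Morita bimodule, which has maximal pair $\pi_P$. By 2.6, $L(\pi_Q)$ is a Morita bimodule. It is in particular an indecomposable $2$-permutation $kI$-module with maximal pair $\pi_P$. By (U), $Y\cong L(\pi_Q)$. ∎

### Two integers

By [Mac, Theorem 2.1] there is a Morita equivalence $\Theta$ from $B_0(H)$ to $B$, for some group $H$ listed in Theorem A. We need some facts about these principal blocks [Er1, Er2]. Write $\mathrm{Ht}(T)=\mathrm{rad}\,P(T)/\mathrm{soc}\,P(T)$. Write $U(T_1,\dots,T_r)$ for a uniserial module with these composition factors, listed from the top.

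- For $\mathrm{PGL}_2(q)$ with $q\equiv3 \pmod 4$, we have $\mathrm{Ht}(k)=U(k,T)\oplus U(T,k)$ and $\mathrm{Ht}(T)=U(k,k)\oplus U(T,\dots,T)$.
- For $\mathrm{PSL}_2(q)$ with $q\equiv3\pmod 4$, we have $\mathrm{Ht}(k)=T_1\oplus T_2$ and $\mathrm{Ht}(T_1)=k\oplus U(T_2,T_1,\dots,T_2)$. The group $\mathrm{PGL}_2(q)$ interchanges $T_1$ and $T_2$.
- For $q\equiv1\pmod 4$, each nontrivial simple module has a uniserial projective cover with second layer $k$. For $\mathrm{PSL}_2(q)$ these simple modules have four-groups as vertices.
- For $A_7$, we have $P(T_{20})=U(T_{20},k,T_{14},k,T_{20})$ and $\mathrm{Ht}(k)=U(T_{14},k,T_{20})\oplus U(T_{20},k,T_{14})$.

In every case the Cartan determinant is $|D|$, and the diagonal Cartan entry of $k$ differs from the other diagonal entries. So $S=\Theta(k)$ is singled out by the Cartan matrix of $B$. We call it the *distinguished* simple module.

Let $H_0$ be the group of type 1, 3 or 5 in Theorem A whose principal block $A_0$ has $l(B)$ simple modules. By 2.2 we can identify Sylow subgroups of $H$ and $H_0$ with $D$ so that both fusion systems equal $\mathcal F$. Proposition 4.2 gives splendid stable equivalences
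$$\Phi:\underline{\mathrm{mod}}\,B\to\underline{\mathrm{mod}}\,A_0,\qquad \Psi:\underline{\mathrm{mod}}\,B_0(H)\to\underline{\mathrm{mod}}\,A_0 .$$
If $H=H_0$, take $\Psi$ to be the identity.

Since $N_{H_0}(D)=DC_{H_0}(D)$, the only trivial source $A_0$-module with vertex $D$ is $k$. Thus $\Psi(k)=k$. Put $\Xi=\Phi\Theta\Psi^{-1}$ and $X=\Xi(k)=\Phi(S)$.

**Lemma 4.3.** *The module $X$ is endotrivial. Define $a_1,a_2\in\mathbb Z$ by the stable isomorphisms $X|_{V_r}\cong\Omega^{a_r}k$. Then $\Omega^{a_r}k$ is, up to isomorphism, the unique odd-dimensional indecomposable summand of $(iS)|_{V_r}$.*

*Proof.* The stable Grothendieck group of $A_0$ has order $|D|$. Dimension therefore identifies it with $\mathbb Z/|D|$. It is generated by $[k]$, and hence by $[X]$. So $\dim X$ is odd, and $X\otimes X^*\cong k\oplus Y$ for some $Y$. Since $\Xi$ preserves Tate Ext groups, $\hat H^*(H_0,Y)=0$.

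The description of $\mathrm{Ht}(k)$ shows that $\underline{\mathrm{mod}}\,A_0$ is the thick subcategory generated by $k$. That subcategory is closed under duals and tensor products, so it contains $Y$. The vanishing of $\hat H^*(H_0,Y)$ now gives $\underline{\mathrm{Hom}}(Y,Y)=0$. So $Y$ is projective and $X$ is endotrivial.

The module $iS$ is a summand of $ikGi\otimes_{kD}X$. On restriction to $V_r$, the latter is a sum of modules $\mathrm{Ind}_Q^{V_r}({}_\varphi X)$ with $\varphi\in\mathrm{Hom}_{\mathcal F}(Q,D)$. For $Q<V_r$ these have only even-dimensional summands. For $Q=V_r$ we have ${}_\varphi X\cong X|_{V_r}$. This proves uniqueness.

Conversely, $X$ is a summand of $\mathrm{Ind}_D^{H_0}(iS)$. Every $H_0$-conjugate of $V_r$ inside $D$ is $D$-conjugate to $V_r$. The Mackey formula now shows that $\Omega^{a_r}k$ does occur. ∎

**Proposition 4.4.** *If $a_1=a_2=0$, then $B$ is good.*

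*Proof.* By 2.1, $X$ has trivial source and vertex $D$, so $X\cong k$. Thus $\Xi$ fixes $k$. It also fixes $\mathrm{Ht}(k)$, the middle term of the Auslander–Reiten triangle from $\Omega k$ to $\Omega^{-1}k$.

Suppose $l(B)=2$. Then $\Xi$ fixes $U(k,T)$, the only summand of $\mathrm{Ht}(k)$ with a nonzero stable map to $k$. That map is unique up to a scalar and has fibre $T$. So $\Xi$ fixes $T$.

Suppose $l(B)=3$. Then $\Xi$ permutes $T_1$ and $T_2$. After composing $\Phi$ with conjugation by an element of $\mathrm{PGL}_2(q)$, we may assume that it fixes both.

In all cases, by 2.6, $\Xi$ is now induced by a Morita self-equivalence fixing every simple module.

For a block $A$, let $\mathcal M(A)$ be the set of indecomposable non-projective modules $Z$ such that $\Omega^2Z\not\cong Z$ and the Auslander–Reiten triangle ending in $Z$ has indecomposable middle term. Stable equivalences of Morita type preserve these sets.

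Modulo its socle, the basic algebra of $A_0$ is a string algebra. By [BuR], each member of $\mathcal M(A_0)$ is the quotient of an indecomposable projective module by the submodule generated by one arrow. When $l(B)\geq2$, the hearts listed above show that these quotients are distinguished by their first two Loewy layers. Hence $\Xi$ fixes every member of $\mathcal M(A_0)$.

We claim that $\Xi'=\Psi^{-1}\Xi\Psi$ fixes all simple $B_0(H)$-modules. We may assume $H\ne H_0$. We know that $\Xi'$ fixes $k$ and every member of $\mathcal M(B_0(H))$. This set contains each simple module $T$ with uniserial projective cover, since $\mathrm{Ht}(T)$ is indecomposable and $\Omega T$, $\Omega^{-1}T$ have different tops.

Only $T_{14}$ for $A_7$ remains. The module $U(T_{14},k,T_{20})$ is fixed, being the only summand of $\mathrm{Ht}(k)$ that receives a nonzero stable map from $T_{20}$. So the cone $U(T_{14},k)$ of that map is fixed. Hence the cone $T_{14}$ of $k\to U(T_{14},k)$ is fixed too. Here both maps are unique up to scalars.

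Since $\Xi'=\Psi^{-1}\Phi\Theta$, the splendid stable equivalence $\Psi^{-1}\Phi$ preserves simple modules. Apply 2.6. ∎

We record one further consequence of the description of $\mathcal M(A_0)$, which does not depend on $a_1,a_2$. If $l(B)=3$, then $|\mathcal M(A_0)|\le6$. For $\mathrm{PSL}_2(q)$ with $q\equiv1\pmod4$, the two nontrivial simple modules and their translates by $\Omega^{\pm1}$ already give six members of $\mathcal M$. By Proposition 4.2 and 2.6,

$$\text{if } l(B)=3,\text{ every member of }\mathcal M(B)\text{ has a four-group as vertex.}\tag{1}$$

### Symmetries

A *symmetry* of $B$ is a map $\delta:kG\to kG$ that stabilises $B$ and has the form
$$\sum\lambda_gg\longmapsto\sum\lambda_g^{2^m}\alpha(g)^{\varepsilon},\qquad m\in\mathbb Z,\quad\alpha\in\mathrm{Aut}(G),\quad\varepsilon=\pm1.$$
It is *negative* if $\varepsilon=-1$. A symmetry acts on modules by twisting, followed by duality if it is negative. It permutes the two $G$-classes of Brauer pairs represented by $(V_1,e_{V_1})$ and $(V_2,e_{V_2})$. We say that it *swaps* if it interchanges them.

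**Proposition 4.5.** *Suppose $B$ has a negative symmetry $\delta$. Then $B$ is good in each of the following cases.*

- (a) $l(B)=2$.
- (b) *A characteristic subgroup of $G$ contains exactly one of $V_1,V_2$.*
- (c) *The symmetry $\delta$ has $\alpha=1$, and $V_1,V_2$ are not $G$-conjugate.*
- (d) *$l(B)=3$, and $\delta$ fixes a simple module with uniserial projective cover.*
- (e) *$G\trianglelefteq\tilde G$, and a defect group $\tilde D$ of a block of $\tilde G$ covering $B$ fuses the two classes of four-subgroups of $\tilde D\cap G$.*
- (f) *$|D|=8$, and an automorphism of $G$ stabilising $B$ moves a simple $B$-module.*

*Proof.* Suppose first that $\delta$ does not swap. After composing with an inner automorphism, $\delta$ fixes $(D,e_D)$. It then fixes the $(B^D)^\times$-class of $i$. It also fixes $S$, since it preserves Cartan numbers. Twisting preserves $\Omega^ak$, and duality sends it to $\Omega^{-a}k$. Lemma 4.3 gives $a_r=-a_r$ for $r=1,2$, so $B$ is good by Proposition 4.4.

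In cases (a)–(c), $\delta$ cannot swap. In case (d), the fixed module has a four-group $V$ as vertex, by (1). The block of its Green correspondent singles out one class of $B$-Brauer pairs $(V,e)$. This class is fixed by $\delta$, so again $\delta$ does not swap.

In cases (e) and (f) it suffices to find an automorphism $\beta$ of $G$ that stabilises $B$ and swaps. Then one of $\delta$ and $\beta\delta$ does not swap.

For (e), let $b$ be the identity of $B$. After conjugation, $\tilde D$ fixes $b$, $\mathrm{Br}_{\tilde D}(b)\ne0$, and $\tilde D\cap G=D$. Since $\mathrm{Br}_{\tilde D}$ kills sums over nontrivial orbits, $\tilde D$ fixes one of the blocks occurring in $\mathrm{Br}_D(b)$. So a suitable element of $\tilde D$ swaps.

For (f), suppose the given automorphism $\beta$ does not swap. An automorphism of $D_8$ stabilising both four-subgroups is inner. We may therefore assume that $\beta$ centralises $D$ and fixes $e_D$. Then $(\beta,1)$ fixes the module $M$ of Proposition 4.2, by uniqueness. Since $M$ induces a stable equivalence, $\beta$ fixes every simple $B$-module, a contradiction. ∎

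## 5. Lifting through a central involution

**Proposition 5.1.** *Let $\hat B$ be a block of $\hat G$ with quaternion defect group $Q$, and suppose $Z=Z(Q)$ is central in $\hat G$. Suppose the block $B$ of $G=\hat G/Z$ dominated by $\hat B$ is good. Then $\hat B$ is splendidly Morita equivalent to a principal block.*

*Proof.* By [KL1] or 2.4, $B$ is splendidly Morita equivalent to $B_0(H)$ for some $H$ in Theorem A or 2.4. Each such $H$ has a double cover $\hat H$ with quaternion Sylow subgroups. Every automorphism of $Q/Z$ lifts to $Q$. We may therefore embed $Q$ in $\hat H$ so that the Morita bimodule $M$ is a summand of $\mathrm{Ind}_{\Delta(Q/Z)}^{G\times H}k$.

Put $\Gamma=(\hat G\times\hat H)/\Delta Z$. View $Z$ as a central subgroup of $\Gamma$, with $\Gamma/Z=G\times H$. Bars denote $Z$-coinvariants. Let $X$ be an indecomposable summand of $\mathrm{Ind}^\Gamma_{\Delta Q/\Delta Z}k$. It is free over $kZ$. We claim that $\bar X$ is indecomposable.

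Let $\hat R\ge Z$ be a $2$-subgroup of $\Gamma$. A permutation basis shows that $\bar X(\hat R/Z)$ is the direct sum of the spaces $\overline{X(R)}$, over all complements $R$ to $Z$ in $\hat R$. Hence
$$\bar X(\hat R/Z)\cong\bigoplus_R\mathrm{Ind}_{N_\Gamma(R)/\hat R}^{N_\Gamma(\hat R)/\hat R}\ \overline{X(R)},\tag{2}$$
where $R$ now runs over the complements up to $N_\Gamma(\hat R)$-conjugacy.

For a nonzero term we may assume $R=\Delta T/\Delta Z$ with $Z\le T\le Q$. The induction functor in (2) then preserves indecomposability:

- If $T\not\cong Q_8$, then $N_\Gamma(\hat R)/C_\Gamma(\hat R)$ is a $2$-group, and Green's indecomposability theorem applies.
- If $T\cong Q_8$, then $T\times1$ is normal in $N_\Gamma(\hat R)$, and $T/Z$ permutes the four complements regularly. So $N_\Gamma(\hat R)/\hat R=(T/Z)\rtimes (N_\Gamma(R)/\hat R)$. Taking coinvariants under the normal $2$-subgroup $T/Z$ undoes the induction and kills no nonzero module.

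Suppose $\overline{X(R)}$ has a nonzero projective summand. Its inclusion lifts to a map from a projective $k[N_\Gamma(R)/R]$-module to $X(R)$. The lift is injective, because both modules are $kZ$-free. So $X(R)$ has a nonzero projective summand, and $R$ is a vertex of $X$.

For a vertex $R$, both $X(R)$ and $\overline{X(R)}$ are indecomposable projective. Vertices with the same product $RZ$ are conjugate in $N_\Gamma(RZ)$. By (2) and 2.5, $\bar X$ has exactly one indecomposable summand. This proves the claim.

By Krull–Schmidt, $M\cong\bar X$ for some such $X$. This $X$ is a $\hat B$-$B_0(\hat H)$-bimodule and a progenerator for $\hat B$. The map $B_0(\hat H)^{\mathrm{op}}\to\mathrm{End}_{\hat B}(X)$ is a map of free $kZ$-modules that is bijective on coinvariants. It is therefore bijective, and $X$ induces the required equivalence. ∎

## 6. Reduction

Theorems A and B will follow from the next statement.

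**Theorem 6.1.** *Every block with dihedral or quaternion defect groups is good.*

Let $B$, a block of $G$ with defect group $D$, be a counterexample, and put $Z=O_{2'}(Z(G))$. Choose it with $(|D|,|G:Z|,|G|)$ lexicographically minimal. Section 4 is then available, and blocks of proper subgroups of $G$ with defect group isomorphic to $D$ are good.

By the Fong–Reynolds equivalence, which is splendid, every block of a normal subgroup covered by $B$ is $G$-stable. By minimality, the character of $Z$ below $B$ is faithful.

**Step 1: $O_2(G)=1$.** Suppose not. If $D$ is dihedral, apply Lemma 4.1 to $Q=O_2(G)$, for which $G_Q=G$. If $D$ is quaternion, then $Z(D)$ is central in $G$, and Proposition 5.1 applies. In both cases $B$ is good, a contradiction.

**Step 2: nilpotent blocks with quaternion defect group $D$ are good.** Let $W$ be the source of the simple module. By 2.3, the deflation of $W$ to $D/Z(D)$ represents the source of the simple module of the Brauer correspondent in the centraliser of $Z(D)$. That module is inflated from a nilpotent block with defect group $D/Z(D)$. Its source is trivial, by minimality or 2.4. So $W$ is torsion by 2.1.

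**Step 3.** *Let $N\trianglelefteq G$ with $N\not\le Z$, and let $c$ be the block of $N$ covered by $B$. Then $|D:D\cap N|\le2$. If $c$ is nilpotent, then $G=ND$, $B$ is nilpotent and $D$ is dihedral.*

If $c$ is not nilpotent, then $D\cap N$ is a noncyclic normal subgroup of $D$, so its index is at most $2$.

Let $c$ be nilpotent. By Step 1, $NZ/Z$ is not a $2$-group. Applying 2.3 to $NZ$ gives a group $L$ of order $|G:NZ|\,|D\cap N|<|G:Z|$. By minimality, the source of the simple $kNDc$-module is not torsion. Step 2 shows that $D$ is dihedral. Then $kNDc$ is not good, so $G=ND$ and $B$ is nilpotent.

By Proposition 4.4, some $a_r$ is nonzero. So the simple $B$-module $S$ does not restrict to a permutation module for $V_r$. But $S|_{NV_r}$ is the simple module of a nilpotent block with defect group $(D\cap N)V_r$. Minimality and 2.4 force $(D\cap N)V_r=D$. Thus $D\cap N$ is not contained in the Frattini subgroup of $D$, and so has index at most $2$.

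**Step 4: $N=E(G)$ is quasisimple and $C_G(N)=Z$.** By Steps 1 and 3, the Fitting subgroup of $G$ is $Z$. So $N\ne1$ and $C_G(N)=Z$. The group $D\cap N$ is a direct product with one factor for each component, and Step 3 shows that each factor is nontrivial.

Suppose there is more than one component. Then $D\cap N$ is a four-group, $|D|=8$, and there are two conjugate components $E_1,E_2$ whose blocks have defect one. The block of $N$ is nilpotent, so $G=ND$. Thus $G$ is a quotient of $E_1\wr C_2$.

The simple $B$-module is then tensor induced from a simple $kE_1$-module with vertex of order at most $2$. That module has trivial source, and tensor induction preserves $2$-permutation modules. So $B$ is good, a contradiction.

**Step 5: $G=ND$.** By the Schreier property, $G/N$ is solvable. Since all covered blocks are stable, $D$ covers every chief factor of $G$ that is a $2$-group. Hence $DN/N$ is a Sylow $2$-subgroup of $G/N$, and it has order at most $2$. Let $N_2/N$ be the normal $2$-complement.

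Suppose $N_2>N$. Since $|G:N_2|\le 2$, there is $N_1\trianglelefteq G$ with $N\le N_1<N_2$ and $r=|N_2:N_1|$ an odd prime. Let $c_1,c_2$ be the covered blocks of $N_1,N_2$. By Step 3, $c_1$ is not nilpotent. The block $B'=kN_1Dc_1$ is good by minimality.

By Clifford theory for prime index, either $c_1=c_2$, or multiplication by $c_2$ is an isomorphism $kN_1c_1\to kN_2c_2$. In the latter case it extends to an isomorphism $B'\to B$. This gives a splendid Morita equivalence, a contradiction.

So $c_1=c_2$. Let $f$ be the number of $N_2$-stable simple $kN_1c_1$-modules. Then
$$3\ge l(kN_2c_2)=rf+\frac{l(kN_1c_1)-f}{r},\qquad l(kN_1c_1)\in\{2,3\}.$$
This forces $r=3$ and $f=0$. So $kN_1c_1$ has three conjugate simple modules $T_0,T_1,T_2$, and $kN_2c_2$ is nilpotent. By Step 3, $B$ is nilpotent and $D$ is dihedral.

A dihedral block has a distinguished simple module, so $D\cap N_1$ must be a four-group. Hence $|D|=8$ and $l(B')=2$. We may assume that $D$ fixes $T_0$ and interchanges $T_1$ and $T_2$.

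The simple $B$-module $S$ restricts to $N_1D$ as $\hat T_0\oplus\mathrm{Ind}\,T_1$, the sum of the two simple $B'$-modules. The second summand has vertex smaller than $D$. Since $B'$ is good, $\hat T_0$ has vertex $D$ and trivial source. So $k$ is a summand of $S|_D$, and $S$ has trivial source. Then $B$ is good, a contradiction.

## 7. The quasisimple groups

We now have $G=ND$, with $N$ quasisimple and $|G:N|\le2$. The group $C_G(N)=Z(N)=Z(G)$ is cyclic of odd order. The identity of $B$ is a non-principal block $c$ of $N$, faithful on $Z(N)$.

Put $D_0=D\cap N$. This group is cyclic of order at least $4$, a four-group, dihedral or quaternion. By Step 3, it is quaternion exactly when $D$ is. All its subgroups are $2$-generated, and none is isomorphic to $C_4\times C_2$. Proposition 4.5(b) gives:

> (†) If $G\ne N$ and $D_0$ is dihedral or a four-group, then $B$ has no negative symmetry.

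Let $\delta_*$ be the map $\sum\lambda_gg\mapsto\sum\lambda_g^2g^{-1}$. It is a negative symmetry of $B$ in either of two situations:

- $c$ contains a character with values in $\mathbb Q(\sqrt{-3})$. Indeed, complex conjugation and the Frobenius at $2$ agree on that field.
- $|Z(N)|$ divides $3$, and $c$ is determined by its central character on $Z(N)$ and the isomorphism type of its defect group.

We now obtain a contradiction for each $N$. Covers and automorphisms of the simple groups are described in [GLS].

### 7.1. Alternating groups

Let $N=A_m$ with $m\neq6$; the group $A_6=\mathrm{PSL}_2(9)$ is treated in 7.4. Then $c$ is also a block of $S_m$, of some weight $w$, so $\delta_*$ is a symmetry. The group $D_0$ is a Sylow $2$-subgroup of $A_{2w}$, so $w\in\{2,3\}$.

If $w=2$, then $G=S_m$, contrary to (†). If $w=3$, the block of $S_m$ has defect group $D_8\times C_2$, so $G=N$. The groups $V_1,V_2$ move four and six points respectively, and Proposition 4.5(c) applies.

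### 7.2. Sporadic groups and exceptional covers

The exceptional covers with odd cyclic centre are triple covers of $A_6$, $A_7$, $G_2(3)$, $\mathrm{PSU}_4(3)$ and $\Omega_7(3)$.

The groups $3.A_6$ and $3.A_7$ have one block of positive defect for each faithful central character, and it has maximal defect. So $\delta_*$ is a symmetry and $D$ is a Sylow subgroup of $G$. Proposition 4.5(c) applies. These cases are also covered by [KLTY].

For covers of $G_2(3)$ and $\mathrm{PSU}_4(3)$, every involution $z$ has $O_2(C_N(z))\cong2^{1+4}_+$. For $z\in Z(D_0)$ this group would lie in $D_0$, which is impossible.

It remains to treat the sporadic groups, their triple covers, and $3.\Omega_7(3)$. For these triple covers, outer automorphisms invert the centre, so $G=N$. We use the following block data, which can be read from the ordinary character tables [At]; see also [La] and [Mac, §5].

None of these groups has a block with quaternion defect groups. A sporadic simple group has no block with cyclic defect groups of order at least $4$, and at most one whose defect groups are four-groups. The faithful blocks with dihedral defect groups have defect group $D_8$ and are unique for their central character. They occur as follows.

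| $N$ | Morita type of the block | Case of 4.5 |
|---|---|---|
| $Fi_{23}$, Baby Monster, $3.Fi_{24}'$, $3.\Omega_7(3)$ | two simple modules | (a) |
| $He$, $Suz$, $Co_1$ | $B_0(A_7)$ | (d) |
| $Fi_{24}'$ | $B_0(\mathrm{PSL}_2(9))$ | (d) |
| $O'N$ | $B_0(\mathrm{PSL}_2(7))$ | (f) |

Thus $\delta_*$ is always a symmetry, and $G=N$ by (†).

In the second row there is a unique simple module with uniserial projective cover. In the third row the three simple modules have distinct dimensions. So (d) applies in both rows. For $O'N$, two of the simple modules are the reductions of the characters of degree $13376$, and the outer automorphism interchanges them. So (f) applies.

### 7.3. Lie type in characteristic 2

Apart from the covers just treated, all blocks of positive defect have maximal defect [CE, Theorem 6.18]. The same holds for the Tits group [At]. So $D_0$ is a Sylow subgroup of $N$. By the theorems of Burnside, Brauer–Suzuki and Gorenstein–Walter, $N/Z(N)$ is $A_7$ or $\mathrm{PSL}_2(q)$ with $q$ odd. These groups are treated in the other subsections.

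### 7.4. Lie type in odd characteristic

Write $N=\mathbf G^F/Z_0$, with $\mathbf G$ simple and simply connected. The Ree groups have abelian Sylow $2$-subgroups and outer automorphism groups of odd order, so they do not occur. Thus $F$ is a Frobenius map over some field $\mathbb F_q$.

Let $b$ be the block of $\mathbf G^F$ dominating $c$. It lies in a series $\mathcal E_2(\mathbf G^F,s)$, with $s$ of odd order. Put $C_s=C^\circ_{\mathbf G^*}(s)\,C_{\mathbf G^*}(s)^F$.

**Lemma 7.1.** *The group $C_s$ lies in no proper Levi subgroup of $\mathbf G^*$.*

*Proof.* Suppose it does. Let $t$ generate $G$ modulo $N$, with $t=1$ if $G=N$. Since $t^2\in N$, there are two possibilities for the automorphism that $t$ induces on $\mathbf G^F$ [GLS, §2.5]:

- It comes from an algebraic automorphism of $\mathbf G$ commuting with $F$.
- It is the product of an inner-diagonal automorphism and a Steinberg endomorphism $F_0$ with $F_0^2=F$.

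In the second case we use restriction of scalars, as in [Ru]. Replace $\mathbf G$ by $\mathbf G\times\mathbf G$, and $F$ by $(x,y)\mapsto(F_0y,F_0x)$. The finite group, its series and our supposition on $C_s$ are unchanged. Now $F_0$ is induced by interchanging the factors. So in both cases $t$ induces an algebraic automorphism $\rho$ commuting with $F$.

For a pair $(\mathbf T,\theta)$ in the rational series of $s$, view $\theta$ as a character of the cocharacter lattice $\Lambda$ of $\mathbf T$. Consider the pairs for which $F$ stabilises a positive system among the coroots killed by $\theta$. They correspond to the maximally split tori of $C^\circ_{\mathbf G^*}(s)$, so they form one $\mathbf G^F$-class. This class is $\rho$-stable, because $b$ is.

Multiply $t$ by an element of $N$ and then take an odd power. We may thus assume that $t$ is a $2$-element and that $\rho$ fixes such a pair $(\mathbf T,\theta)$.

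Let $W^\circ\trianglelefteq W_1$ be the Weyl groups of $C^\circ_{\mathbf G^*}(s)$ and $C_s$, acting on $\Lambda$. Then $W_1$ fixes $\theta$ and contains every $F$-fixed Weyl group element that fixes $\theta$. It is normalised by $F$ and $\rho$, and it contains the action of $\rho^2$. By our supposition, $\Lambda_1=\Lambda^{W_1}$ is nonzero.

*Claim: $\Lambda_1^\rho\ne0$.* If $\rho$ is inner on $\mathbf G$, it acts as an element of $W_1$, and the claim is clear. If $\mathbf G$ was doubled, then $\Lambda_1$ is the direct sum of two parts interchanged by $\rho$. Since $\rho^2$ is trivial on $\Lambda_1$, the claim follows.

Otherwise $\mathbf G$ has type $A$, $D$ or $E_6$. Its proper Levi subgroups have only components of types $A$ and $D$. As $s$ has odd order, $C^\circ_{\mathbf G^*}(s)$ is therefore a Levi subgroup. Since $\mathbf G$ is simply connected, the quotient $\bar\Lambda$ of $\Lambda$ by the span of the coroots killed by $\theta$ is torsion-free.

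Put $a=|W_1:W^\circ|$, an odd divisor of $|Z(\mathbf G)|$. Suppose $\Lambda_1^\rho=0$. Then the group $W_1\langle\rho\rangle/W^\circ$, of order $2a$, has no nonzero fixed vector on $\bar\Lambda$. The sum of its elements therefore annihilates $\bar\Lambda$. As this group fixes $\theta$, we obtain $\theta^{2a}=1$, and so $s^a=1$. There are three cases.

- If $a=1$, then $s=1$.
- In type $A$, the eigenvalues of a lift of $s$ lie in one coset of the group of $a$th roots of unity. So $C_s$ permutes the eigenspaces transitively and acts irreducibly.
- In type $E_6$ with $a=3$, the element $s$ has order $3$ and disconnected centraliser $C_s$. This centraliser has type $A_2^3.3$ or $D_4T_2.3$, and $s$ is quasi-isolated [Bon].

Each case contradicts our supposition. The claim is proved.

Let $\mathbf L$ be the centraliser of the subtorus with cocharacter lattice $\Lambda_1^\rho$. It is a proper Levi subgroup, stable under $F$ and $\rho$. A generic element of $\Lambda_1^\rho$ defines a $\rho$-stable parabolic subgroup with Levi complement $\mathbf L$. The Weyl group of $\mathbf L$ contains $W_1$, so $C_s\le\mathbf L^*$. Finally, $\rho$ fixes $e_s^{\mathbf L}$, because it fixes $(\mathbf T,\theta)$.

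The kernel $K$ of the surjection $\mathbf G^F\rtimes\langle\rho\rangle\to G$ sending $\rho$ to $t$ centralises $\mathbf G^F$, and hence $\mathbf G$. By Corollary 3.3, $B$ is torsion equivalent to a block of a proper subgroup of $G$. This contradicts minimality. ∎

**Types $B$, $C$, $D$, including ${}^3D_4$.** Quasi-isolated elements have $2$-power order [Bon], so $s=1$. The only unipotent $2$-block is the principal block ([CE, Theorem 21.14], [En]). This is a contradiction.

**Type $A$.** Let $\mathbf G^F=\mathrm{SL}_d^\epsilon(q)\le\tilde G=\mathrm{GL}_d^\epsilon(q)$, where $\epsilon=-1$ indicates the unitary group. By [Bro], $b$ is covered by a block of $\tilde G$ whose defect group $\tilde D$ is a Sylow $2$-subgroup of $C_{\tilde G}(\tilde s)$. Here $\tilde s$ is a lift of $s$ of odd order.

By Lemma 7.1, an odd-order group of $F$-fixed scalars permutes the eigenvalues of $\tilde s$ transitively. So all $F$-orbits on the eigenvalues have the same length, and
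$$C_{\tilde G}(\tilde s)\cong\mathrm{GL}^\epsilon_m(q^u)^v,\qquad d=muv,\quad uv\text{ odd}.$$
Up to conjugacy, $D_0$ is the image of $\tilde D\cap\mathbf G^F$ in $N$.

If $m\ge4$, or if $m\ge2$ and $v>1$, then $\tilde D\cap\mathbf G^F$ contains $Q_8\times Q_8$. So $D_0$ has a section $C_2^4$, which is impossible. If $m=3$ and $v=1$, then $D_0$ contains both $Q_8$ and a four-group, which is also impossible. Two cases remain:

- $m=1$. Then $D_0$ is abelian of even rank $v-1$. So it is a four-group, and $G\ne N$.
- $m=2$ and $v=1$. Then $D_0$ is a Sylow $2$-subgroup of $\mathrm{PSL}_2(q^u)$, and $\tilde D$ acts on it as a Sylow $2$-subgroup of $\mathrm{PGL}_2(q^u)$.

In view of (†), and of Proposition 4.5(e) for $\tilde G/Z_0$, it suffices to find a negative symmetry.

Let $*$ denote the map $g\mapsto g^{-1}$, so that $\mathrm{Out}(N)\times\langle*\rangle$ acts on the blocks of $N$. The transpose-inverse automorphism sends every conjugacy class of $\tilde G$ to its inverse. Also, the blocks covered by a given block of $\tilde G$ are $\tilde G$-conjugate. Hence the stabiliser of $c$ is not contained in $\mathrm{Out}(N)$.

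Since $4\nmid d$, the Sylow $2$-subgroups of $\mathrm{Out}(N)$ are abelian. A Sylow $2$-subgroup of the stabiliser containing $G/N$ therefore has an element $\alpha*$, with $\alpha$ centralising $G/N$. As $H^2(G/N,Z(N))=0$, a representative of $\alpha$ extends to $G$. This gives the required symmetry.

**Exceptional types.** Let $e$ be the order of $q$ modulo $4$, and choose $\epsilon=\pm1$ with $q\equiv\epsilon\pmod4$. By [En] and [KM, Theorem 1.2], $b$ is labelled by an $e$-cuspidal pair $(\mathbf L,\lambda)$ of quasi-central defect. A defect group of $b$ contains $Z(\mathbf L)^F_2$, and it is central if $\mathbf L=\mathbf G$.

If the $e$-split part of $Z(\mathbf L)$ had rank at least $2$, then $D_0$ would contain $C_4\times C_2$. So the rank is $1$. The tables for $\ell=2$ in [En] and [KM] leave the following possibilities, where $\omega$ denotes a primitive cube root of unity.

1. $\mathbf G^F=E_7(q)$, $s=1$ and $\lambda=E_6^\epsilon[\omega]$.
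2. $\mathbf G^F=G_2(q)$, and $C^\circ_{\mathbf G^*}(s)^F$ has type $A_2^{-\epsilon}(q)$.
3. $\mathbf G^F=E_6^{-\epsilon}(q)$, and $C^\circ_{\mathbf G^*}(s)^F$ has type $A_2^{-\epsilon}(q^3)$.
4. $\mathbf G^F=E_8(q)$, and $C_{\mathbf G^*}(s)^F$ has type $E_6^{-\epsilon}(q)A_2^{-\epsilon}(q)$. Here $\mathbf L$ has type $E_7$, and $\lambda$ corresponds to $E_6^{-\epsilon}[\omega]$.

In case 1, the covering block of the adjoint group $N.2$ has dihedral defect groups [En, §3.2], in which $D_0$ has index $2$. The block $c$ contains two unipotent characters of different degrees, so $D_0$ is not cyclic. These characters have values in $\mathbb Q(\sqrt{-3})$ [Ge], so $\delta_*$ is a symmetry. This contradicts (†) if $G\ne N$, and Proposition 4.5(e) if $G=N$.

In cases 2–4, $Z(\mathbf G^F)$ has odd order. By the same tables, $b$ contains characters corresponding to all three unipotent characters of the $A_2$ factor. Their degrees have the form
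$$h,\qquad h\,q_1(q_1-\epsilon),\qquad h\,q_1^3,\qquad\text{where }q_1\in\{q,q^3\}.$$
Put $2^a=(q-\epsilon)_2\ge4$. The middle character has height at least $a$. So $D_0$ is quaternion, of order at least $2^{a+2}$, by 2.2.

In cases 2 and 3, the blocks in the series of $s$ are all conjugate under diagonal automorphisms [KM]. Choose $\mathbf T$ dual to a maximal torus of $C^\circ_{\mathbf G^*}(s)$ with $(q_1+\epsilon)^2$ rational points. Then $V=\mathbf T_2^F$ is a four-group. The Broué–Michel formula [BDR, §4] gives $\mathrm{Br}_V(e_s^{\mathbf G})\ne0$. So $D_0$ contains a four-group, a contradiction.

In case 4, $Z(\mathbf L)^F$ lies in a root subgroup $J\cong\mathrm{SL}_2(q)$. The centre of $J$ is generated by the involution $z$ of $D_0$, and $J\trianglelefteq C_N(z)$. Since $C_N(z)$ controls the fusion of the block, $D_0\cap J$ is strongly closed in $D_0$. It has order at least $4$, and it is proper because $|J|_2=2^{a+1}$.

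So not all elements of order $4$ are fused. As $c$ is not nilpotent, $l(c)=2$. By 2.2, the degrees $h$ and $hq^3$ must be the two height zero degrees, and then $q(q-\epsilon)=q^3\pm1$. This is impossible.

All cases are excluded, and Theorem 6.1 is proved. ∎

## 8. Proofs of Theorems A and B

For dihedral defect groups, torsion equivalences are splendid. Theorem A therefore follows from Theorem 6.1 and the classification of principal blocks in [KL1].

For quaternion defect groups, Theorem 6.1 and [KL2] give a torsion equivalence with one of the listed principal blocks. These blocks have distinct Cartan matrices. By 2.1, the source is one of eight endotrivial modules, and together with the principal block it determines the source algebra. The last assertion of Theorem B follows from Theorem A, 2.4 and Proposition 5.1. ∎

## References

- [At] J. Conway, R. Curtis, S. Norton, R. Parker, R. Wilson, *Atlas of Finite Groups*, Oxford, 1985.
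- [Bl] F. Bleher, Dihedral blocks with two simple modules, arXiv:0912.0987.
- [BP] R. Boltje, P. Perepelitsky, $p$-permutation equivalences between blocks of group algebras, arXiv:2007.09253.
- [Bon] C. Bonnafé, Quasi-isolated elements in reductive groups, *Comm. Algebra* 33 (2005).
- [BDR] C. Bonnafé, J.-F. Dat, R. Rouquier, Derived categories and Deligne–Lusztig varieties II, *Ann. of Math.* 185 (2017).
- [BR] C. Bonnafé, R. Rouquier, Catégories dérivées et variétés de Deligne–Lusztig, *Publ. Math. IHÉS* 97 (2003).
- [Bou] S. Bouc, Résolutions de foncteurs de Mackey, *Proc. Sympos. Pure Math.* 63 (1998).
- [BY] S. Bouc, E. Yalçın, Borel–Smith functions and the Dade group, *J. Algebra* 311 (2007).
- [Bra] R. Brauer, On 2-blocks with dihedral defect groups, *Symposia Math.* XIII (1974).
- [Bro] M. Broué, Les $\ell$-blocs des groupes $GL(n,q)$ et $U(n,q^2)$ et leurs structures locales, *Astérisque* 133–134 (1986).
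- [BuR] M. Butler, C. Ringel, Auslander–Reiten sequences with few middle terms and applications to string algebras, *Comm. Algebra* 15 (1987).
- [CE] M. Cabanes, M. Enguehard, *Representation Theory of Finite Reductive Groups*, Cambridge, 2004.
- [CT] J. Carlson, J. Thévenaz, Torsion endo-trivial modules, *Algebr. Represent. Theory* 3 (2000).
- [CEKL] D. Craven, C. Eaton, R. Kessar, M. Linckelmann, The structure of blocks with a Klein four defect group, *Math. Z.* 268 (2011).
- [EEKLS] C. Eaton, F. Eisele, R. Kessar, M. Linckelmann, A. A. Schaeffer Fry, On 2-blocks with quaternion defect groups, arXiv:2608.12052.
- [Ei] F. Eisele, $p$-adic lifting problems and derived equivalences, *J. Algebra* 356 (2012).
- [En] M. Enguehard, Sur les $l$-blocs unipotents des groupes réductifs finis quand $l$ est mauvais, *J. Algebra* 230 (2000).
- [Er1] K. Erdmann, Principal blocks of groups with dihedral Sylow 2-subgroups, *Comm. Algebra* 5 (1977).
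- [Er2] K. Erdmann, *Blocks of Tame Representation Type and Related Algebras*, Lecture Notes in Math. 1428, 1990.
- [Ge] M. Geck, Character values, Schur indices and character sheaves, *Represent. Theory* 7 (2003).
- [GLS] D. Gorenstein, R. Lyons, R. Solomon, *The Classification of the Finite Simple Groups, Number 3*, AMS, 1998.
- [KeL] R. Kessar, M. Linckelmann, Descent of equivalences and character bijections, in *Geometric and Topological Aspects of the Representation Theory of Finite Groups*, Springer, 2018.
- [KM] R. Kessar, G. Malle, Quasi-isolated blocks and Brauer's height zero conjecture, *Ann. of Math.* 178 (2013).
- [KL1] S. Koshitani, C. Lassueur, Splendid Morita equivalences for principal 2-blocks with dihedral defect groups, *Math. Z.* 294 (2020).
- [KL2] S. Koshitani, C. Lassueur, Splendid Morita equivalences for principal blocks with generalised quaternion defect groups, *J. Algebra* 558 (2020).
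- [KLTY] S. Koshitani, C. Lassueur, İ. Tuvay, D. Yılmaz, Maximal defect 2-blocks with dihedral defect groups up to splendid Morita equivalence, arXiv:2611.22560.
- [KP] B. Külshammer, L. Puig, Extensions of nilpotent blocks, *Invent. Math.* 102 (1990).
- [La] P. Landrock, The non-principal 2-blocks of sporadic simple groups, *Comm. Algebra* 6 (1978).
- [Li1] M. Linckelmann, *The Block Theory of Finite Group Algebras* I, II, Cambridge, 2018.
- [Li2] M. Linckelmann, On splendid derived and stable equivalences between blocks of finite groups, *J. Algebra* 242 (2001).
- [Li3] M. Linckelmann, Stable equivalences of Morita type for self-injective algebras and $p$-groups, *Math. Z.* 223 (1996).
- [Mac] N. Macgregor, Morita equivalence classes of tame blocks of finite groups, *J. Algebra* 608 (2022).
- [Mar] A. Marcus, On equivalences between blocks of group algebras: reduction to the simple components, *J. Algebra* 184 (1996).
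- [Mi] S. Miller, Relatively endotrivial complexes, *J. Pure Appl. Algebra* 229 (2025).
- [Ol] J. Olsson, On 2-blocks with quaternion and quasidihedral defect groups, *J. Algebra* 36 (1975).
- [OA] OpenAI, Donovan's conjecture over algebraically closed fields, preprint, September 2026, github.com/openai/math.
- [Ri] J. Rickard, Finite group actions and étale cohomology, *Publ. Math. IHÉS* 80 (1994).
- [Ru] L. Ruhstorfer, Derived equivalences and equivariant Jordan decomposition, arXiv:2010.04468.
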